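\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\mm}{\mathsf m}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Polynomial ergodic averages on Lie groups]{Noncommutative Ergodic Averages over Polynomial Submanifolds of Arbitrary Lie Groups}
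\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the maximal and the individual ergodic theorem for averages over polynomial submanifolds of an arbitrary Lie group. Let $P:\R^k\to G$ be a polynomial map with $P(0)=1$, and let $G$ act by trace-preserving automorphisms on a semifinite von Neumann algebra. For every $1<p<\infty$, the averages of the action over $P(t)$, $|t|<r$, $r\geq1$, satisfy a maximal $L^p$ inequality. As $r\to\infty$ they converge bilaterally almost uniformly to the projection onto the elements fixed by all $P(t)$. No amenability, spectral gap or curvature is assumed. To our knowledge the result is new already for measure-preserving actions of $SL_2(\R)$. The case $G=\R^n$ settles a conjecture of Lai and Liu.

Neither transference nor dilations are available in this generality. Instead, we factor a polynomial curve into monomial one-parameter pieces, chosen so that the average is always smoothing in the direction and at the scale of the last piece. The pieces are then removed one at a time by one-dimensional Littlewood--Paley theory.
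\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main results}

\subsection{Background and motivation}
Junge and Xu \cite{JX} proved the maximal and individual ergodic theorems for a flow on a noncommutative $L^p$-space. Their theory has since been extended in two directions. One enlarges the acting group, to free groups \cite{AD}, groups of polynomial growth \cite{HLW} and amenable groups \cite{CW}. The other keeps the group abelian and averages over thin sets. Hong, Li, Ricard and Wang \cite{HLRW} treated polynomial sequences in $\Z$. Lai and Liu \cite{LL} obtained the maximal inequality for polynomial submanifolds of $\R^n$, proved convergence along the radii $2^m$, and conjectured convergence along all radii.

In this paper we join the two directions. The question is whether a polynomial trajectory obeys the ergodic theorem when neither the algebra nor the acting group is commutative. We show that it does, in every Lie group and for every $p>1$.

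\subsection{Classical averages and the geometric setting}
Let a Lie group $G$ act on a measure space, preserving the measure, and consider
\begin{equation}\label{eq:classical}
 \frac1{|B_k(r)|}\int_{|t|<r}f(P(t)z)\,dt,
 \qquad B_k(r)=\{t\in\R^k:|t|<r\}.
\end{equation}
For $G=\R^n$, the maximal inequality follows by transference from the work of Stein and Wainger \cite{SW}. The corresponding theory on nilpotent groups is due to Christ \cite{Ch} and Ricci and Stein \cite{RS}. The general theorem of Christ, Nagel, Stein and Wainger \cite{CNSW} concerns small $r$ only.

For large $r$ and non-nilpotent $G$ we know of two kinds of earlier results. Shah \cite{Sh}, using Ratner's theorems, proved that polynomial trajectories equidistribute on homogeneous spaces of finite volume. His theorem applies to every starting point, but only to continuous functions and to these particular actions. For general actions of semisimple groups there are pointwise theorems for radial averages, due to Nevo and Stein \cite{NS} and Margulis, Nevo and Stein \cite{MNS}, and for Haar averages over regular families of domains; see Gorodnik and Nevo \cite{GN}. These do not cover averages over a curve such as
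\begin{equation}\label{eq:model}
 P(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix}
 \begin{pmatrix}1&0\\t&1\end{pmatrix}\in SL_2(\R).
\end{equation}
Here two noncommuting flows run with the same clock. Such averages are delicate: the means of $U^nV^n$, for unitaries $U$ and $V$, can diverge even when $U$ and $V$ generate a solvable group \cite{BL}.

\subsection{Notation and main results}
Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. The norm of a family in $L^p(\M;\ell^\infty)$ is written $\|\sup_ix_i\|_p$. This norm and bilateral almost uniform (b.a.u.) convergence are recalled in Appendix \ref{app}. Throughout, $G$ is a real Lie group with Lie algebra $\fg$ of dimension $d$, and $\alpha$ is a $w^*$-continuous action of $G$ by trace-preserving $*$-automorphisms of $\M$.

\begin{definition}
A smooth map $P:\R^k\to G$ is \emph{polynomial} if $\Ad P(t)$, $\Ad P(t)^{-1}$ and the logarithmic derivatives $P(t)^{-1}\partial_iP(t)\in\fg$ are polynomials in $t$.
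\end{definition}

Polynomial maps form a group under pointwise multiplication. They include all maps with polynomial entries into a closed subgroup of $SL_n(\R)$, the exponentials of polynomials when $G$ is nilpotent, and all products
\[
 \exp(p_1(t)Y_1)\cdots\exp(p_s(t)Y_s)
\]
with real polynomials $p_i$ and ad-nilpotent $Y_i\in\fg$. After a left translation we may assume that $P(0)=1$. Set
\[
 N_r^P(x)=\frac1{|B_k(r)|}\int_{|t|<r}\alpha_{P(t)}(x)\,dt .
\]

\medskip
\noindent\textbf{(A) The maximal ergodic theorem.}

\begin{theorem}\label{thm:max}
Let $P:\R^k\to G$ be polynomial with $P(0)=1$. For $1<p\leq\infty$ and $x\in L^p(\M)$,
\[
 \Big\|\sup_{r\geq1}N_r^P(x)\Big\|_p\lesssim_{p,P}\|x\|_p .
\]
The constant depends neither on $\M$ nor on the action.
\end{theorem}

\noindent\textbf{(B) The individual ergodic theorem.}
Let $F_P$ be the orthogonal projection of $L^2(\M)$ onto the elements fixed by every $\alpha_{P(t)}$.

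\begin{theorem}\label{thm:ind}
Let $P$ be as above and $1<p<\infty$. Then $F_P$ extends to a contraction of $L^p(\M)$, and for every $x\in L^p(\M)$
\begin{equation}\label{eq:tail}
 \lim_{R\to\infty}\Big\|\sup_{r\geq R}\big(N_r^P(x)-F_P(x)\big)\Big\|_p=0 .
\end{equation}
In particular $N_r^P(x)\to F_P(x)$ in norm and b.a.u.\ as $r\to\infty$.
\end{theorem}

\noindent\textbf{(C) Two special cases.}
When $\M$ is commutative we obtain the following statement. We have not found it in the literature even for the curve \eqref{eq:model}.

\begin{corollary}\label{cor:comm}
Let $G$ act measurably on a standard $\sigma$-finite measure space, preserving the measure, and let $P$ be as above. For $f\in L^p$, $1<p<\infty$, the supremum of the averages \eqref{eq:classical} over $r\geq1$ has $L^p$ norm $\lesssim_{p,P}\|f\|_p$. As $r\to\infty$, the averages converge almost everywhere to the projection of $f$ onto the functions invariant under the group generated by $P(\R^k)$.
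\end{corollary}

\begin{corollary}\label{cor:nil}
\begin{enumerate}
\item Let $G$ be nilpotent and $P(t)=\exp\big(\sum_{1\leq|\gamma|\leq D}t^\gamma Y_\gamma\big)$. Then Theorem \ref{thm:max} holds with the supremum over all $r>0$, and with a constant depending only on $p$, $k$, $D$ and the step of $G$.
\item Let $G=\R^n$ and let $P$ be a polynomial of finite type at $0$, that is, its nonconstant coefficients span $\R^n$. For $x\in L^p(\M)$, $1<p<\infty$, the averages $N_r^P(x)$ converge b.a.u., as $r\to\infty$, to the projection of $x$ onto the fixed points of the action.
\end{enumerate}
\end{corollary}

The first part contains the polynomial maximal theorems of \cite{LL}. The second is the conjecture in \cite[Section 8.2.2]{LL}. That abelian statement is much easier than Theorem \ref{thm:ind}, and the substance of this paper lies in the non-nilpotent case. For general $G$ we make no claim about $r<1$, about uniformity in the coefficients of $P$, or about $p=1$.

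\subsection{Proof ideas and the main difficulties}
The known proofs for $\R^n$ and nilpotent groups transfer the problem to the group, and then use dilations to compare the singular average with a ball average. For $SL_2(\R)$ neither step is available. The decay of matrix coefficients is no substitute, since a general action has no spectral gap.

We reduce to curves by polar coordinates and simplify a curve by repeatedly cancelling a factor $\exp(t^nY)$ on its right. The proof has three parts.

First, we give a criterion for the average at radius $r$ to be almost invariant under $\exp(sr^nY)$ for small $s$, in every unitary representation. It comes from cutting the curve into short windows, as in \cite{Sh}, and applying the iterated $TT^*$ method of \cite{Ch,RS} to the increments.

Second, this almost invariance allows us to trade the factor for the maximal function of a single flow. The range of $p$ is enlarged by the bootstrap of \cite{NSW,DR}, which was brought to the noncommutative setting in \cite{HWW}. No Calder\'on--Zygmund decomposition is needed.

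Third, every polynomial curve can be reduced to a constant by cancellations that all satisfy the criterion. This is the main new point. We filter the Lie algebra by weighted brackets, in the spirit of \cite{CNSW}, but with weights of both signs. Polynomial growth forces the leading part of the velocity to be nilpotent, and the Bruhat decomposition then provides cancellations that shrink the filtration. The procedure is related to the reduction theory of linear differential equations \cite{Mos,BV} and to the structure of groups over polynomial rings \cite{So}. An arbitrary factorization of the curve would not be enough for our purpose.

\subsection{Organization of the paper}
Section \ref{sec:model} describes the model case and states three propositions, one for each part above. They are proved in Sections \ref{sec:L2}, \ref{sec:Lp} and \ref{sec:red}. Section \ref{sec:erg} derives the main results. Appendix \ref{app} lists the facts from noncommutative analysis that we use.

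\medskip
\emph{Notation.} The relation $a\lesssim b$ means $a\leq Cb$. The constant may depend on $k$, $d$, the Lebesgue exponents and bounds for the degrees of the polynomials involved, but never on $\M$ or $\alpha$. We write $\|\cdot\|_{p\to p}$ for operator norms and $\chi_E$ for the indicator of a set $E$.

\section{A model case and three propositions}\label{sec:model}

Let $E_+,E_-,H$ be the standard basis of $\mathfrak{sl}_2(\R)$. The curve \eqref{eq:model} is $P(t)=\exp(tE_+)\exp(tE_-)$, and its velocity is
\[
 X(t)=P(t)^{-1}P'(t)=E_++E_-+tH-t^2E_- .
\]
Over a window of length $1/r$ at time $rt$ the curve moves by about
\[
 r^{-1}X(rt)=(r^{-1}E_+)+tH-(t^2-r^{-2})(rE_-).
\]
The basis $r^{-1}E_+$, $H$, $rE_-$ has the same commutation relations for every $r$. In this basis, the displayed vectors converge to a family that generates the Lie algebra. Products of increments should therefore fill a box whose side in the direction $E_-$ has length $r$. This is exactly the size of the last factor of $P$. Once that factor is removed, only a one-parameter group remains.

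We now set up the general case. Fix $k$ and put $\phi(t)=kt^{k-1}\chi_{[0,1]}(t)$. For a polynomial $X(t)=\sum_jt^jX_j$ with $X_j\in\fg$, let $P_X$ be the solution of $P^{-1}P'=X$, $P(0)=1$. Let $\fh(X)$ be the Lie algebra generated by the $X_j$. The curve $P_X$ lies in the corresponding connected subgroup.

Denote by $\PP_D$ the set of $X$ such that $X(t)$ and $\Ad P_X(t)^{\pm1}|_{\fh(X)}$ are polynomials of degree at most $D$. Put
\[
 A_r^X=\int\alpha_{P_X(rt)}\,\phi(t)\,dt .
\]
Let $\mm_p(X)$ be the best constant in $\|\sup_{r\geq1}A_r^Xx\|_p\leq\mm_p(X)\|x\|_p$ for positive $x\in L^p(\M)$.

A \emph{move} for $X$ is a pair $(n,Y)$, where $n\geq1$ is an integer, $Y\in\fh(X)$, and $\ad Y$ is nilpotent on $\fh(X)$. Its \emph{result} is
\begin{equation}\label{eq:move}
 \widetilde X(t)=e^{t^n\ad Y}X(t)-nt^{n-1}Y .
\end{equation}
Thus
\begin{equation}\label{eq:factor}
 P_X(t)=P_{\widetilde X}(t)\exp(t^nY).
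\end{equation}
Clearly $\fh(\widetilde X)\subset\fh(X)$, and $X\in\PP_D$ implies $\widetilde X\in\PP_{D+nd}$.

Put $m=2d^2$ and $\Omega=([-1,1]\times[0,1]^2)^m$, with points $u=(t_\nu,a_\nu,b_\nu)_{\nu\leq m}$. For $0<\ell\leq r$ consider the ordered product of increments
\[
 \Phi_{r,\ell}(u)=\prod_{\nu=1}^m P_X(rt_\nu+\ell a_\nu)^{-1}P_X(rt_\nu+\ell b_\nu).
\]

\begin{definition}\label{def:reg}
Let $N\geq1$ and $K\geq3$. A move $(n,Y)$ is \emph{$(N,K)$-regular} if for every $r\geq K$ there are $\ell\in(0,r]$ and real polynomials $q_0,\dots,q_m$ in $u$, of degree at most $N$, such that $\sup_\Omega|q_0|=1$, $\sup_\Omega|q_\nu|\leq K$ and
\begin{equation}\label{eq:reg}
 q_0\,r^nY=\sum_{\nu=1}^mq_\nu\,\Phi_{r,\ell}^{-1}\,\partial_{b_\nu}\Phi_{r,\ell}.
\end{equation}
\end{definition}

\begin{proposition}\label{prop:L2}
If $(n,Y)$ is an $(N,K)$-regular move for $X$, then for $r\geq K$ and $s\in\R$
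\[
 \big\|A_r^X(\alpha_{\exp(sr^nY)}-1)\big\|_{2\to2}\lesssim(K|s|)^c,
 \qquad c=\frac1{6Nm}.
\]
\end{proposition}

\begin{proposition}\label{prop:Lp}
For every $1<p<\infty$ there is a finite set $I_p\subset(1,2]$ with the following property. If $\widetilde X$ is the result of an $(N,K)$-regular move for $X$, then
\[
 \mm_p(X)\lesssim(\log K)^2+\max_{q\in I_p}\mm_q(\widetilde X).
\]
\end{proposition}

\begin{proposition}\label{prop:red}
For every $D$ there is $N=N(D,d)$ with the following property. For each $X\in\PP_D$ there are $K\geq3$ and a sequence of at most $N$ successive $(N,K)$-regular moves that takes $X$ to $0$. Moreover, the exponents $n$ are at most $N$, and all intermediate polynomials belong to $\PP_N$.
\end{proposition}

\section{The $L^2$ estimate}\label{sec:L2}

We shall use the sublevel set estimate for a polynomial $q$ of degree at most $N$ on a fixed box $\Omega$ (see \cite{CaW}):
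\begin{equation}\label{eq:sub}
 \big|\{u\in\Omega:|q(u)|\leq\eta\sup\nolimits_\Omega|q|\}\big|\lesssim\eta^{1/N}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:L2}]
We may assume $0<K|s|<1$. Take $\ell$ and $q_\nu$ from Definition \ref{def:reg}. Write $\Phi=\Phi_{r,\ell}$, $\varepsilon=\ell/r\leq1$ and $U_s=\alpha_{\exp(sr^nY)}$. We have
\[
 A_r^X=\int_{-1}^1B_t\,dt,\qquad
 B_t=\int_0^1\phi(t+\varepsilon b)\,\alpha_{P_X(rt+\ell b)}\,db .
\]
By the Cauchy--Schwarz inequality, $(A_r^X)^*A_r^X\leq\Theta:=2\int_{-1}^1B_t^*B_t\,dt$ on $L^2(\M)$. Furthermore
\[
 \Theta^m=\int_\Omega\alpha_{\Phi(u)}W(u)\,du,\qquad
 W=\chi_\Omega\prod_{\nu=1}^m2\phi(t_\nu+\varepsilon a_\nu)\phi(t_\nu+\varepsilon b_\nu).
\]
The function $W$ is a polynomial with bounded coefficients, multiplied by the indicator of a convex subset of $\Omega$. Its supremum and total variation are therefore bounded uniformly in $\varepsilon$.

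Fix a smooth $\theta:\R\to[0,1]$ that vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. For $0<\eta<1$ put $W_\eta=\theta(q_0/\eta)W$. By \eqref{eq:sub}, $\|W-W_\eta\|_1\lesssim\eta^{1/N}$.

Consider the vector field $V=\sum_\nu(q_\nu/q_0)\partial_{b_\nu}$. On $\Omega$ the field $\theta(q_0/\eta)V$ has $C^1$ norm $\lesssim K\eta^{-2}$. Hence $\operatorname{div}(W_\eta V)$ is a measure of total mass $\lesssim K\eta^{-2}$.

Let $x,y\in L^2(\M)$ be unit vectors, with $x$ smooth for the action. By \eqref{eq:reg}, differentiating $\Phi$ along $V$ amounts to right translation in the direction $r^nY$. Thus
\[
 \frac d{ds}\int W_\eta\,\langle\alpha_{\Phi(u)}U_sx,y\rangle\,du
 =\int W_\eta\,V\langle\alpha_{\Phi(u)}U_sx,y\rangle\,du .
\]
Integration by parts bounds the right side by $CK\eta^{-2}$. Smooth vectors are dense, so the choice $\eta=(K|s|)^{1/3}$ gives
\[
 \|\Theta^m(U_s-1)\|_{2\to2}\lesssim\eta^{1/N}+K|s|\eta^{-2}\lesssim(K|s|)^{1/(3N)}.
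\]
Finally let $z=(U_s-1)x$ with $\|x\|_2=1$. H\"older's inequality for the spectral measure of $\Theta$ yields
\[
 \|A_r^Xz\|_2^2\leq\langle\Theta z,z\rangle
 \leq\langle\Theta^mz,z\rangle^{1/m}\|z\|_2^{2-2/m}
 \lesssim(K|s|)^{1/(3Nm)}.\qedhere
\]
\end{proof}

\section{The $L^p$ estimate}\label{sec:Lp}

In this section we prove Proposition \ref{prop:Lp}. Fix a finite set $J$ of integers $j$ with $2^j\geq K$, and put $T_j=A_{2^j}^X$. Let $M_p$ be the best constant in $\|\sup_{j\in J}T_jx\|_p\leq M_p\|x\|_p$ for $x\geq0$. It is finite, and $M_\infty\leq1$.

For $x\geq0$ and $2^{j-1}<r\leq2^j$ we have $A_r^Xx\leq2^kA^X_{2^j}x$. There are only $O(\log K)$ integers $j$ with $1\leq2^j<K$. So it suffices to prove the required bound for $M_p$, uniformly in $J$.

\subsection{Littlewood--Paley decomposition along one flow}
Let $\beta_s=\alpha_{\exp(sY)}$ and $\lambda_j=2^{nj}$. For a Schwartz function $\psi$ on $\R$ and $\lambda>0$, put $\psi[\lambda]=\int\check\psi(s)\beta_{\lambda s}\,ds$. Then $(\psi_1\psi_2)[\lambda]=\psi_1[\lambda]\psi_2[\lambda]$. Let $g(\zeta)=e^{-\pi\zeta^2}$ and $\psi(\zeta)=g(\zeta/2)-g(\zeta)$. By strong continuity,
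\begin{equation}\label{eq:dec}
 T_jx=T_jg[\lambda_j]x+\sum_{l\geq0}T_j\psi[2^{-l}\lambda_j]x .
\end{equation}
We have $g(s-a)\lesssim g(s/2)$ for $|a|\leq1$. For $x\geq0$, \eqref{eq:factor} therefore gives
\[
 T_jg[\lambda_j]x=\int\alpha_{P_{\widetilde X}(2^jt)}\beta_{\lambda_jt^n}g[\lambda_j]x\,\phi(t)\,dt
 \leq C\,A_{2^j}^{\widetilde X}g[2\lambda_j]x .
\]
By (A3), the elements $g[\lambda]x$ have a common majorant of norm $\lesssim\|x\|_p$. Hence
\begin{equation}\label{eq:main}
 \Big\|\sup_{j\in J}T_jg[\lambda_j]x\Big\|_p\lesssim\mm_p(\widetilde X)\|x\|_p,\qquad1<p<\infty.
\end{equation}

To treat the other terms, let $(\epsilon_j)$ be independent random signs and define
\[
 R_lx=\sum_{j\in J}\epsilon_jT_j\psi[2^{-l}\lambda_j]x .
\]
We regard $R_l$ as an operator from $L^p(\M)$ to the $L^p$-space of $L^p(\M)$-valued random variables.

Since $\psi$ vanishes to second order at $0$, we can write $\psi=\psi_1\psi_2$ with $\psi_1(\zeta)=\zeta e^{-\pi\zeta^2/8}$ and with $\psi_2$ a Schwartz function vanishing at $0$. As $\int\check\psi_1=0$, Proposition \ref{prop:L2} gives
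\[
 \|T_j\psi_1[2^{-l}\lambda_j]\|_{2\to2}
 \leq\int|\check\psi_1(s)|\,\|T_j(\beta_{s2^{-l}\lambda_j}-1)\|_{2\to2}\,ds
 \lesssim\min(1,K2^{-l})^c .
\]
By the spectral theorem, $\sum_j\|\psi_2[2^{-l}\lambda_j]x\|_2^2\lesssim\|x\|_2^2$. Consequently
\begin{equation}\label{eq:R2}
 \|R_l\|_{2\to2}\lesssim\min(1,K2^{-l})^c .
\end{equation}

\subsection{Interpolation and iteration}
Let $1<q<\infty$ and define $p_0<2$ by $1/p_0=1/2+1/(2q)$. Then $q$ is the conjugate exponent of $p_0'/2$. The adjoint $T_j^*$ is an average of automorphisms, so $|T_j^*z|^2\leq T_j^*|z|^2$. If $y\geq0$ and $T_jy\leq a$ for all $j\in J$, it follows that
\[
 \tau\Big(y\sum_j|T_j^*z_j|^2\Big)\leq\sum_j\tau\big(T_j(y)|z_j|^2\big)\leq\tau\Big(a\sum_j|z_j|^2\Big).
\]
Hence $(z_j)\mapsto(T_j^*z_j)$ has norm at most $M_q^{1/2}$ on the column space $L^{p_0'}(\M;\ell^2_c)$. By duality, $(x_j)\mapsto(T_jx_j)$ has the same bound on $L^{p_0}(\M;\ell_c^2)$. Taking adjoints gives it on the row space as well. With (A4) and (A5) we obtain $\|R_l\|_{p_0\to p_0}\lesssim M_q^{1/2}$. Interpolating with \eqref{eq:R2} and summing in $l$, we find for $p_0<p_1\leq2$ that
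\begin{equation}\label{eq:Rp}
 \sum_{l\geq0}\|R_l\|_{p_1\to p_1}\lesssim(1+M_q)^{1/2}\log K\lesssim M_q+(\log K)^2 .
\end{equation}
By \eqref{eq:R2}, this also holds for $q=\infty$ with $p_0=p_1=2$.

Put $\Lambda=\mm_{p_1}(\widetilde X)+M_q+(\log K)^2$ and let $x\geq0$. By \eqref{eq:dec}, \eqref{eq:main}, \eqref{eq:Rp} and (A4), we can write $T_jx=x_j+y_j+z_j$ with $0\leq x_j\leq a_0$, where the three operators
\[
 a_0,\qquad a_1=\Big(\sum_j|y_j|^2\Big)^{1/2},\qquad a_2=\Big(\sum_j|z_j^*|^2\Big)^{1/2}
\]
have $L^{p_1}$ norm $\lesssim\Lambda\|x\|_{p_1}$. For $\lambda>0$, the projection $e=\bigwedge_{i=0}^2\chi_{[0,\lambda]}(a_i)$ satisfies
\[
 \sup_{j\in J}\|eT_j(x)e\|_\infty\leq3\lambda,\qquad
 \tau(1-e)\lesssim\big(\Lambda\|x\|_{p_1}/\lambda\big)^{p_1}.
\]
So the positive maps $T_j$ are of weak type $(p_1,p_1)$. By (A2),
\begin{equation}\label{eq:step}
 M_p\lesssim\mm_{p_1}(\widetilde X)+M_q+(\log K)^2,\qquad p_1<p<\infty .
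\end{equation}
For a given $q$, a suitable choice of $p_1$ makes \eqref{eq:step} available for every $p$ with $1/p<1/2+1/(2q)$. Starting from $q=\infty$ and applying it $i$ times, we reach every $p$ with $1/p<1-2^{-i}$. This proves Proposition \ref{prop:Lp}. \qed

\section{Reduction of polynomial curves}\label{sec:red}

This section proves Proposition \ref{prop:red} and does not involve the action. Let $0\neq X\in\PP_D$ and $\fh=\fh(X)$.

\subsection{Weights and complexity}
A \emph{weighting of level} $\kappa\geq0$ for $X$ consists of a basis $(e_i)$ of $\fh$ and real numbers $w_i$ such that the spaces $\fh_w=\operatorname{span}\{e_i:w_i\geq w\}$ satisfy
\begin{equation}\label{eq:weight}
 [\fh_w,\fh_{w'}]\subset\fh_{w+w'},\qquad X_j\in\fh_{j+1-\kappa}\quad(j\geq0).
\end{equation}
Let $\bar\fh=\bigoplus_w\fh_w/\fh_{>w}$ be the associated graded Lie algebra. The \emph{symbol} $\bar X_j$ is the class of $X_j$ in degree $j+1-\kappa$. We call the weighting \emph{tight} if the symbols generate $\bar\fh$. In the model case $\kappa=2$, and $E_+,H,E_-$ have weights $-1,0,1$.

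\begin{lemma}\label{lem:weights}
There is a positive integer $Q=Q(d)$ such that the following hold.
\begin{enumerate}
\item There is a least level $\kappa=\kappa(X)$ at which $X$ has a weighting. It belongs to $Q^{-1}\Z\cap[0,D+1]$.
\item At this level there is a tight weighting whose filtration is contained in that of every other weighting of level $\kappa$. Each of its weights is a sum of at most $d$ numbers $j+1-\kappa$ with $0\leq j\leq D$.
\item If $\kappa(X)>0$, the graded algebra of this weighting is not nilpotent.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Zero weights give a weighting of level $D+1$. For a fixed basis, \eqref{eq:weight} is a system of linear inequalities in $(w_i,\kappa)$. It requires $w_c\geq w_a+w_b$ whenever $e_c$ occurs in $[e_a,e_b]$, and $w_c\geq j+1-\kappa$ whenever $e_c$ occurs in $X_j$. We add the inequality $\kappa\geq0$.

There are at most $d+1$ unknowns, the coefficients are integers of modulus at most $2$, and the constant terms are integers. The minimum of $\kappa$ is attained on a minimal face of this polyhedron. By Cramer's rule it is rational, with denominator bounded in terms of $d$. As the basis varies, only finitely many such systems occur, so the overall minimum is attained.

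(2) Let $\fh_w$ be the span of the iterated brackets of $X_{j_1},\dots,X_{j_s}$ with $s\geq1$ and $\sum_i(j_i+1-\kappa)\geq w$. This filtration exhausts $\fh$, satisfies \eqref{eq:weight} and jumps only at points of $Q^{-1}\Z$. It is contained in the filtration of any weighting of level $\kappa$, so it vanishes for large $w$. An adapted basis gives a weighting, which is tight by construction. The last assertion holds because a Lie algebra of dimension at most $d$ is spanned by brackets of at most $d$ generators.

(3) Suppose that $\bar\fh$ is nilpotent. Its lower central series consists of graded ideals. Choose the $e_i$ so that their classes form a basis adapted to this series, and let $l_i\geq1$ be the index of the last term containing the class of $e_i$. If $e_c$ occurs in $[e_a,e_b]$, then either $w_c>w_a+w_b$, or $w_c=w_a+w_b$ and $l_c\geq l_a+l_b$. For small $\varepsilon>0$, the numbers $w_i+\varepsilon l_i$ therefore form a weighting of level $\kappa-\varepsilon$. This contradicts minimality.
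\end{proof}

We call the weighting in (2) \emph{canonical}, and write $\sigma(X)$ for the sum of its weights. The \emph{complexity} of $X$ is the triple
\[
 \big(\dim\fh(X),\ \kappa(X),\ \sigma(X)\big),
\]
ordered lexicographically. The polynomial $0$ has complexity $(0,0,0)$. By the lemma, $\sigma(X)\in Q^{-1}\Z$ and $-d^2\kappa(X)\leq\sigma(X)\leq d^2(D+1)$. So the set of all complexities is well ordered, and only finitely many of them occur on each $\PP_D$.

\subsection{Regular moves}

\begin{lemma}\label{lem:reg}
Suppose that $X\in\PP_D$ has a tight weighting of level $\kappa$.
\begin{enumerate}
\item If $n\geq1$ is an integer and $Y\in\fh_n$, then $(n,Y)$ is an $(N,K)$-regular move for some $K$, where $N$ depends only on $D$ and $d$.
\item If $\kappa>0$, then $\xi=\sum_j\bar X_j$ is ad-nilpotent in $\bar\fh$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify the vector spaces $\fh$ and $\bar\fh$ by means of the basis. Put $\delta_re_i=r^{w_i}e_i$, $\ell=r^{1-\kappa}$ and $\bar X(t)=\sum_jt^j\bar X_j$. Let $\varepsilon=1$ if $\kappa=0$, and $\varepsilon=0$ otherwise.

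By \eqref{eq:weight}, as $r\to\infty$ the bracket $[v,v']_r=\delta_r^{-1}[\delta_rv,\delta_rv']$ converges to the bracket of $\bar\fh$. For the same reason,
\[
 Z_r(t,b):=\delta_r^{-1}\ell X(rt+\ell b)
 =\sum_j(t+r^{-\kappa}b)^j\,r^{j+1-\kappa}\delta_r^{-1}X_j
 \longrightarrow\bar X(t+\varepsilon b).
\]
The linear maps
\[
 S_r(t,a,b)=\delta_r^{-1}\Ad\big(P_X(rt+\ell a)^{-1}P_X(rt+\ell b)\big)\delta_r
\]
on $\fh$ solve $\partial_bS_r=S_r\circ[Z_r(t,b),\cdot]_r$, with $S_r(t,a,a)=I$. Hence they converge locally uniformly to the solution of
\[
 \partial_bS=S\circ\ad\bar X(t+\varepsilon b),\qquad S(t,a,a)=I .
\]
Note that $S(t,a,b)^{-1}=S(t,b,a)$.

If $\kappa>0$, then $e^{b\ad\xi}=S(1,0,b)$ is a limit of polynomials in $b$ of degree at most $D$. It is therefore a polynomial, and (2) follows.

We turn to (1). The operator $\ad Y$ raises the filtration, so $(n,Y)$ is a move. Writing $S_{r,\nu}=S_r(t_\nu,a_\nu,b_\nu)$, we have
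\[
 c_{r,\nu}(u):=\delta_r^{-1}\big(\Phi_{r,\ell}^{-1}\partial_{b_\nu}\Phi_{r,\ell}\big)
 =(S_{r,\nu+1}\cdots S_{r,m})^{-1}Z_r(t_\nu,b_\nu).
\]
These are polynomials in $u$ of degree at most $2mD$. They converge to polynomials $c_\nu$, given by the same formula with $S$ and $\bar X$. We claim that the $c_\nu(u)$ span $\bar\fh$ for some $u\in\Omega$.

Let $V_i$ be the span of the vectors $S^{(1)}\cdots S^{(i)}\bar X(t)$, where $|t|\leq1$ and each $S^{(j)}$ is a value of $S$ on $[-1,1]\times[0,1]^2$. The spaces $V_i$ increase, and $V_0\neq0$ is the span of the symbols. If $V_i=V_{i+1}$, then $V_i$ is invariant under all these values of $S$, and so under every $\ad\bar X(t)$. By tightness it then equals $\bar\fh$. Thus $V_{d-1}=\bar\fh$.

Choose a basis of $\bar\fh$ consisting of vectors $S^{(1)}\cdots S^{(d-1)}\bar X(t)$. To each of them assign a block of $2d-1$ consecutive factors, with parameters chosen so that the factors are
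\[
 S^{(1)},\ \dots,\ S^{(d-1)},\ S(t,0,0),\ (S^{(d-1)})^{-1},\ \dots,\ (S^{(1)})^{-1}.
\]
Take all remaining factors equal to $I$. This is possible since $m\geq d(2d-1)$. Each block has product $I$, so the vector $c_\nu(u)$ at the middle of a block is the assigned basis vector. The claim follows.

Hence for a fixed choice of $\dim\fh$ indices $\nu$, the determinant $q_0$ of the vectors $c_{r,\nu}$ converges to a nonzero polynomial. Since $Y\in\fh_n$, the vector $\delta_r^{-1}r^nY$ stays bounded. Cramer's rule gives
\[
 q_0\,\delta_r^{-1}r^nY=\sum_\nu q_\nu c_{r,\nu},
\]
with polynomials $q_\nu$ of degree at most $2dmD$ that are bounded on $\Omega$ uniformly for large $r$. Applying $\delta_r$ and dividing by $\sup_\Omega|q_0|$, we obtain \eqref{eq:reg}.
\end{proof}

\subsection{Lowering the complexity}
The next lemma uses the graded form of the Jacobson--Morozov theorem, familiar from Vinberg's theory. We refer to \cite{Kn} for the structure theory of real reductive groups.

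\begin{lemma}\label{lem:lie}
Let $\fk=\bigoplus_{w\in\mathbb Q}\fk_w$ be a finite-dimensional graded real Lie algebra that is not nilpotent. Let $\xi\in\fk$ be ad-nilpotent, and suppose that the degrees of its homogeneous components lie in one class modulo $\Z$. Then there are $y_n\in\fk_n$, $n=1,2,\dots$, such that the homogeneous components of
\[
 \cdots e^{\ad y_2}e^{\ad y_1}\xi
\]
do not generate $\fk$.
\end{lemma}

\begin{proof}
We may assume that the components of $\xi$ generate $\fk$, since otherwise we take $y_n=0$. In a solvable Lie algebra the ad-nilpotent elements form the nilradical, which is graded. If $\fk$ were solvable, its nilradical would thus contain the components of $\xi$, and $\fk$ would be nilpotent. So the quotient $\fs$ of $\fk$ by its radical is a nonzero graded semisimple algebra.

It suffices to prove the assertion in $\fs$ and to lift the $y_n$. We write $\xi$ again for its image, a nonzero nilpotent element of $\fs$. All derivations of $\fs$ are inner, so there is $Z\in\fs_0$ with $\ad Z=w$ on $\fs_w$.

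Let $\mathfrak l=\bigoplus_{w\in\Z}\fs_w$, and let $L$ be the corresponding connected group of inner automorphisms of $\fs$. A Cartan involution that sends $Z$ to $-Z$ preserves $\mathfrak l$, so $L$ is reductive. Let $\fa\ni Z$ be a maximal abelian subspace of the $(-1)$-eigenspace of this involution. Then $\fa\subset\fs_0\subset\mathfrak l$.

By the Jacobson--Morozov theorem there is $\eta\in\fs$ with $[[\xi,\eta],\xi]=2\xi$. Keep only the part of $\eta$ whose degrees are opposite to those of $\xi$ modulo $\Z$. The identity remains true, and now $Z'=[\xi,\eta]$ belongs to $\mathfrak l$. By Morozov's lemma, $Z'$ is the neutral element of an $\mathfrak{sl}_2$-triple. So $\ad Z'$ is diagonalizable over $\R$, and $Z'=gZ_0$ for some $g\in L$ and $Z_0\in\fa$.

Let $\fn$ be the sum of the eigenspaces of $\ad Z_0$ in $\fs$ with positive eigenvalue. It is a proper subalgebra normalized by $\fa$, and $\xi\in g\fn$.

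Choose minimal parabolic subgroups $B$ and $B_0$ of $L$, attached to Weyl chambers of $\fa$ whose closures contain $Z$ and $Z_0$ respectively. Then $B_0$ preserves $\fn$. Every element of $B$ is a product $uz$, where $z$ fixes $Z$ and
\[
 u\in U:=\exp\Big(\bigoplus_{n=1}^\infty\ad\fs_n\Big).
\]
By the Bruhat decomposition, $g=uzvb_0$ with $u,z$ as above, $v$ normalizing $\fa$, and $b_0\in B_0$. Therefore $u^{-1}\xi\in zv\fn$.

The subalgebra $zv\fn$ is normalized by $Z$, because $(zv)^{-1}Z=v^{-1}Z\in\fa$. So it is a proper graded subalgebra, and it contains all components of $u^{-1}\xi$. Finally, correcting one degree at a time, we can write $u^{-1}\in U$ as $\cdots e^{\ad y_2}e^{\ad y_1}$ with $y_n\in\fs_n$.
\end{proof}

\begin{lemma}\label{lem:round}
Let $0\neq X\in\PP_D$. There are at most $d(D+1)$ successive moves, with exponents at most $d(D+1)$, whose result has smaller complexity than $X$. Each of them is of the kind described in Lemma \ref{lem:reg}(1).
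\end{lemma}

\begin{proof}
Fix the canonical weighting of $X$, with level $\kappa$, filtration $(\fh_w)$ and graded algebra $\bar\fh$. Its weights are at most $d(D+1)$. Consider the transformations \eqref{eq:move} with $Y\in\fh_n$. They preserve the conditions $X_j\in\fh_{j+1-\kappa}$, so each transformed polynomial has symbols in the same algebra $\bar\fh$. We first find a list of such transformations after which the symbols no longer generate $\bar\fh$.

Suppose that $\kappa=0$. All weights are then positive, so $\fh$ is nilpotent and $[\fh,\fh]\neq\fh$. Use the pairs $(j+1,X_j/(j+1))$, $0\leq j\leq D$, formed from the original coefficients. Modulo $[\fh,\fh]$, such a pair subtracts $t^jX_j$. At the end all coefficients lie in the proper subalgebra $[\fh,\fh]$. The symbols lie in its associated graded subalgebra, which is proper in $\bar\fh$.

Suppose that $\kappa>0$. The term $nt^{n-1}Y$ in \eqref{eq:move} has symbol zero, since $n>n-\kappa$. So the pair $(n,Y)$ replaces the sum $\xi$ of the symbols by $e^{\ad\bar Y}\xi$, where $\bar Y$ is the class of $Y$ in degree $n$. By Lemmas \ref{lem:weights}(3) and \ref{lem:reg}(2), Lemma \ref{lem:lie} applies to $\bar\fh$ and $\xi$. We use the pairs $(n,Y_n)$, $1\leq n\leq d(D+1)$, with $Y_n\in\fh_n$ a lift of $y_n$.

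In both cases, run through the list and stop as soon as the symbols fail to generate $\bar\fh$. Before that moment the coefficients generate $\fh$ and the fixed weighting is tight. Each transformation performed is thus a move covered by Lemma \ref{lem:reg}(1).

Let $\widetilde X$ be the polynomial at which we stop. If $\fh(\widetilde X)\neq\fh$, the dimension has dropped. Otherwise the fixed weighting is a weighting for $\widetilde X$, so $\kappa(\widetilde X)\leq\kappa$. If equality holds, the canonical filtration of $\widetilde X$ is contained in $(\fh_w)$. The two differ, since only the first is tight for $\widetilde X$. Hence $\sigma(\widetilde X)<\sigma(X)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:red}]
Apply Lemma \ref{lem:round} repeatedly. After $i$ rounds the polynomial belongs to $\PP_{D_i}$, where $D_i$ depends only on $D$, $d$ and $i$.

Consider the tree of all strictly decreasing sequences of complexities whose $i$-th term occurs on $\PP_{D_i}$. It is finitely branching and has no infinite branch, so it is finite by K\"onig's lemma. Hence $0$ is reached after a number of rounds bounded in terms of $D$ and $d$. The number of moves, their exponents and all degrees are then bounded as well. Lemma \ref{lem:reg}(1) gives the regularity.
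\end{proof}

\section{The ergodic theorems}\label{sec:erg}

Let $P:\R^k\to G$ be polynomial with $P(0)=1$. For $\omega\in S^{k-1}$, let $X^\omega$ be the velocity of the curve $s\mapsto P(s\omega)$. It depends polynomially on $\omega$ and belongs to a fixed class $\PP_D$. With $d\omega$ the normalized measure on the sphere, polar coordinates give
\begin{equation}\label{eq:polar}
 N_r^P=\int_{S^{k-1}}A_r^{X^\omega}\,d\omega .
\end{equation}

\subsection{The maximal ergodic theorem}

\begin{proof}[Proof of Theorem \ref{thm:max}]
The case $p=\infty$ is trivial. Take $N$ from Proposition \ref{prop:red}. For $X\in\PP_D$, let $K(X)$ be one plus the infimum of the numbers $K$ for which the conclusion of that proposition holds. Since $\mm_q(0)\leq1$, at most $N$ applications of Proposition \ref{prop:Lp} give
\begin{equation}\label{eq:curve}
 \mm_p(X)\lesssim(\log K(X))^2,\qquad1<p<\infty .
\end{equation}

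We claim that $K$ is a semialgebraic function of the coefficients of $X$. The space $\fh(X)$ is spanned by brackets of length at most $d$. The maps $\Ad P_X^{\pm1}|_{\fh(X)}$ are polynomials of bounded degree, determined by linear differential equations whose coefficients are given by $X$. Conditions \eqref{eq:move} and \eqref{eq:reg} involve only these objects, and all degrees and the number of moves are bounded by $N$. So the existence of a reduction with a given $K$ is a first-order statement about $(X,K)$ over the ordered field $\R$. The claim follows from the Tarski--Seidenberg theorem \cite{BCR}.

It follows that
\begin{equation}\label{eq:int}
 \int_{S^{k-1}}(\log K(X^\omega))^2\,d\omega<\infty .
\end{equation}
This is obvious for $k=1$. For $k\geq2$, cover the sphere by finitely many stereographic images of cubes. On each cube, $K(X^\omega)$ is a root of a nonzero polynomial whose coefficients are polynomials in the coordinates. If $a$ is the leading coefficient, then $K(X^\omega)\leq C/|a|$. Now \eqref{eq:sub} gives \eqref{eq:int}.

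The theorem follows from \eqref{eq:polar}, \eqref{eq:curve}, \eqref{eq:int} and Minkowski's inequality.
\end{proof}

\subsection{The individual ergodic theorem}
We need the following case of Moore's theorem on the Mautner phenomenon \cite{Moo}.

\smallskip
\noindent\emph{In a unitary representation of a connected Lie group, the vectors fixed by a one-parameter subgroup with ad-nilpotent generator are fixed by its normal closure. In particular they form an invariant subspace.}
\smallskip

\begin{lemma}\label{lem:curves}
Let $X\in\PP_D$, and let $F_X$ be the orthogonal projection onto the common fixed points of the $\alpha_{P_X(t)}$. For every $x\in L^2(\M)$,
\[
 \lim_{R\to\infty}\Big\|\sup_{r\geq R}(A_r^Xx-F_Xx)\Big\|_2=0 .
\]
\end{lemma}

\begin{proof}
We use induction on the number of regular moves needed to reach $0$. The case $X=0$ is trivial. Let $(n,Y)$ be the first move, $\widetilde X$ its result, and $\beta_s=\alpha_{\exp(sY)}$.

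The stabilizer of a vector is a closed subgroup of $G$. If it contains the curve $P_X$, its Lie algebra contains $\fh(X)$. So $F_X$ projects onto the fixed points of the connected group with Lie algebra $\fh(X)$. In particular $F_X\beta_s=F_X$ and $F_X\leq F_{\widetilde X}$.

Fix $\rho>1$ and put
\[
 \mathsf n(x)=\lim_{J\to\infty}\Big\|\sup_{j\geq J}(A_{\rho^j}^Xx-F_Xx)\Big\|_2 .
\]
By \eqref{eq:curve}, $\mathsf n$ is a continuous seminorm on $L^2(\M)$. We show that it vanishes on two classes of vectors that span a dense subspace.

If $x=\beta_sy-y$, then $F_Xx=0$. By Proposition \ref{prop:L2}, $\|A_r^Xx\|_2=O(r^{-c})$ as $r\to\infty$. This is summable along $r=\rho^j$, so $\mathsf n(x)=0$.

If $x$ is fixed by $\beta$, then $A_r^Xx=A_r^{\widetilde X}x$ by \eqref{eq:factor}. By Moore's theorem these averages are again fixed by $\beta$, and so is their limit $F_{\widetilde X}x$. Hence this limit is fixed by every $\alpha_{P_X(t)}$ and equals $F_Xx$. The induction hypothesis gives $\mathsf n(x)=0$.

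Thus $\mathsf n=0$. To pass to all radii, let $x\geq0$. For $\rho^j\leq r\leq\rho^{j+1}$,
\[
 \rho^{-k}A_{\rho^j}^Xx\leq A_r^Xx\leq\rho^kA_{\rho^{j+1}}^Xx .
\]
If $\pm(A_{\rho^j}^Xx-F_Xx)\leq a$ for all $j\geq J$, it follows that
\[
 \pm(A_r^Xx-F_Xx)\leq\rho^ka+(\rho^k-1)F_Xx\qquad(r\geq\rho^J).
\]
The limit in the lemma is therefore at most $(\rho^k-1)\|x\|_2$. Let $\rho\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ind}]
Put $L_P=\int F_{X^\omega}\,d\omega$, a positive contraction of the Hilbert space $L^2(\M)$. By \eqref{eq:polar}, Lemma \ref{lem:curves} and dominated convergence, \eqref{eq:tail} holds for $p=2$ with $L_P$ in place of $F_P$. The dominating function is supplied by \eqref{eq:curve} and \eqref{eq:int}.

To identify $L_P$, fix $t_0$ and consider the polynomial map $P_1(t)=P(t_0)^{-1}P(t_0+t)$. Large balls are almost invariant under translation by $t_0$, so
\[
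 \|N_r^P-\alpha_{P(t_0)}N_r^{P_1}\|_{2\to2}\to0 .
\]
Hence $L_P=\alpha_{P(t_0)}L_{P_1}$, and $L_P^2=L_P^*L_P=L_{P_1}^2$. Positive square roots are unique, so $L_{P_1}=L_P$ and $\alpha_{P(t_0)}L_P=L_P$. As $t_0$ was arbitrary, $L_P=F_PL_P$. On the other hand, $F_PN_r^P=F_P$ gives $F_PL_P=F_P$. Thus $L_P=F_P$.

On $L^1(\M)\cap\M$, the map $F_P$ is the $L^2$-limit of maps that are contractive on every $L^p(\M)$. So it extends to a contraction of $L^p(\M)$.

Given $p\neq2$, choose $1<q<\infty$ with $p$ strictly between $2$ and $q$. For $x\in L^1(\M)\cap\M$, the maximal norm in \eqref{eq:tail} tends to $0$ in $L^2$ and is bounded in $L^q$. By (A1) it tends to $0$ in $L^p$. Theorem \ref{thm:max} and density extend this to all $x\in L^p(\M)$. The b.a.u.\ convergence follows from (A6).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:comm}]
Apply the two theorems to the action $\alpha_gf=f(g^{-1}\,\cdot)$ on $L^\infty$ and to the polynomial map $t\mapsto P(t)^{-1}$. In this case \eqref{eq:tail} implies convergence almost everywhere.
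\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nil}]
(1) Let $G_0$ be the simply connected free nilpotent group with the same step as $G$ and with generators $Z_\gamma$, $1\leq|\gamma|\leq D$. Let $P_0(t)=\exp(\sum_\gamma t^\gamma Z_\gamma)$. For $\varepsilon>0$, the assignment $Z_\gamma\mapsto\varepsilon^{|\gamma|}Y_\gamma$ defines a homomorphism $G_0\to G$, and hence an action of $G_0$ on $\M$. For this action $N_r^{P_0}=N_{\varepsilon r}^P$. The constant in Theorem \ref{thm:max} for $P_0$ does not depend on the action. So it bounds the supremum over $r\geq\varepsilon$ uniformly, and we let $\varepsilon\to0$.

(2) Apply Theorem \ref{thm:ind} to $P-P(0)$. The closed subgroup generated by its image is connected and lies in no hyperplane, so it is $\R^n$. The limit is therefore the projection onto the fixed points of the action, and it is unchanged by $\alpha_{P(0)}$.
\end{proof}

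\appendix
\section{Facts from noncommutative analysis}\label{app}

General references are \cite{JX,PX}. The action $\alpha$ extends to a strongly continuous group of isometries of $L^p(\M)$ for $p<\infty$.

\medskip
\noindent(A1) The quantity $\|\sup_ix_i\|_p$ is the infimum of $\|a\|_{2p}\sup_i\|y_i\|_\infty\|b\|_{2p}$ over all factorizations $x_i=ay_ib$. It is a norm, and it equals the supremum of the norms of the finite subfamilies. For self-adjoint $x_i$ it is the infimum of $\|a\|_p$ over all $a$ with $\pm x_i\leq a$ for every $i$. If $1/p=(1-\theta)/p_0+\theta/p_1$, then
\[
 \Big\|\sup_ix_i\Big\|_p\leq\Big\|\sup_ix_i\Big\|_{p_0}^{1-\theta}\Big\|\sup_ix_i\Big\|_{p_1}^\theta .
\]

\noindent(A2) Let $T_j$ be positive maps that are contractive on $\M$, and let $\Lambda\geq1$. Suppose that for all $x\in L^{p_1}_+(\M)$ and $\lambda>0$ there is a projection $e$ with $eT_j(x)e\leq\lambda$ for all $j$ and $\tau(1-e)\leq(\Lambda\|x\|_{p_1}/\lambda)^{p_1}$. Then $\|\sup_jT_jx\|_p\lesssim\Lambda\|x\|_p$ for $p_1<p<\infty$ \cite[Theorem 3.1]{JX}.

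\medskip
\noindent(A3) For a flow $\beta$ of trace-preserving automorphisms, the averages $\frac1{2\lambda}\int_{-\lambda}^\lambda\beta_s\,ds$, $\lambda>0$, satisfy the maximal inequality on $L^p(\M)$ for $p>1$, with a constant depending only on $p$ \cite{JX}. The same is true of the operators $g[\lambda]$ of Section \ref{sec:Lp}, which are convex combinations of these averages.

\medskip
\noindent(A4) For $1<p\leq2$, the Khintchine inequality of \cite{LP} states that $(\mathbb E\|\sum_j\epsilon_jx_j\|_p^p)^{1/p}$ is comparable to
\[
 \inf_{x_j=y_j+z_j}\Big\|\Big(\sum_j|y_j|^2\Big)^{1/2}\Big\|_p+\Big\|\Big(\sum_j|z_j^*|^2\Big)^{1/2}\Big\|_p .
\]
The two terms are the column norm and the row norm. Each of them is in duality with the norm of the same kind for the conjugate exponent.

\medskip
\noindent(A5) Let $\psi$ be a Schwartz function with $\psi(0)=0$, and let $1<p<\infty$. For every finitely supported sequence with $|c_i|\leq1$,
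\[
 \Big\|\sum_{i\in\Z}c_i\psi[2^i]x\Big\|_p\lesssim_{p,\psi}\|x\|_p .
\]
Indeed, $\sum_ic_i\psi(2^i\zeta)$ satisfies Mikhlin's condition uniformly. It is therefore a Fourier multiplier of $L^p(\R;L^p(\M))$, since $L^p(\M)$ is a UMD space \cite{PX,HNVW}. Transference for the group $\R$ \cite{CoW} carries the bound to the flow $\beta$.

\medskip
\noindent(A6) A family $x_r$ tends to $0$ b.a.u.\ if for each $\varepsilon>0$ there is a projection $e$ with $\tau(1-e)\leq\varepsilon$ and $\|ex_re\|_\infty\to0$. This holds whenever $\|\sup_{r\geq R}x_r\|_p\to0$ for some $p<\infty$. To see it, we may assume that the $x_r$ are self-adjoint. Choose $R_i$ and $a_i$ with $\pm x_r\leq a_i$ for $r\geq R_i$ and $\|a_i\|_p^p\leq\varepsilon2^{-i}i^{-p}$. Then $e=\bigwedge_{i\geq1}\chi_{[0,1/i]}(a_i)$ has the required properties.

\end{document}
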